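\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Real analytic approximation]{A characterization of real analytic approximation in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the real Banach spaces on whose open subsets every continuous map can be approximated by real analytic maps, with a prescribed continuous error. Two cases left open by Kurzweil's theorem of 1954 are settled in this way. First, that theorem holds without separability, so analytic approximation is possible in every Hilbert space. Second, a separable space admits analytic approximation as soon as it carries one separating analytic function, with no condition on the radii of convergence. In particular, every continuous function on $c_0$ is a uniform limit of analytic functions. Finally, we show that an $L_1$ predual admits analytic approximation exactly when it is separable and its unit ball is weak stable.
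\end{abstract}

\maketitle

\section{Introduction}

A real Banach space $X$ is said to \emph{admit analytic approximation} if the following holds. For every open set $U\subset X$, every Banach space $Y$ and all continuous maps $f:U\to Y$ and $\ep:U\to(0,\infty)$, there is a real analytic map $g:U\to Y$ such that $\|f(x)-g(x)\|<\ep(x)$ for every $x\in U$. Finite-dimensional spaces have this property by the work of Whitney \cite{Wh}. Kurzweil \cite{K1} proved it for every \emph{separable} space with a separating polynomial, that is, a polynomial $P$ with $P(0)=0$ and $\inf_{\|x\|=1}|P(x)|>0$. He also showed that such a polynomial is necessary in uniformly convex spaces \cite{K2}.

Two basic cases fall outside this theorem. The first one is that of nonseparable Hilbert spaces, where Toru\'nczyk \cite{To} obtained approximation by $C^\infty$ maps. The second one is $c_0$, which has no separating polynomial. Fry \cite{Fr}, and independently Cepedello Boiso and H\'ajek \cite{CH}, approximated the \emph{uniformly} continuous functions on $c_0$ by analytic ones. Let us call a function $q:X\to\R$ \emph{separating} if $\{x:q(x)<c\}$ is nonempty and bounded for some $c$. The result in \cite{CH} covers uniformly continuous functions on separable spaces having a separating analytic function whose radii of convergence are bounded away from zero. The natural questions are then whether Kurzweil's theorem needs separability, and whether all continuous functions on $c_0$ can be approximated. We know of no previous answer to either of them, and we refer to \cite[Chapter 7]{HJ} for an account of the subject.

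There has been progress in other directions. Deville, Fonf and H\'ajek \cite{DFH} approximated norms by analytic norms in separable polyhedral spaces. Azagra, Fry and Keener \cite{AFK} added control of Lipschitz constants under Kurzweil's hypotheses. Fine approximation of orders zero and one is the subject of a recent preprint of Wang \cite{Wa}, which treats separable spaces with a separating polynomial. We have seen only part of that preprint, so we cannot exclude some overlap with our separable corollaries; nothing from it is used here.

The obstacle in both questions is the same. An approximant is built from infinitely many functions of the form $q(k(x-y))$, and their complex extensions must be summable on one common neighborhood of each point. Our way around it resembles a step in the proof by L\'opez-P\'erez and Medina \cite[Theorem 2.3]{LM} that purely atomic $L_1$ preduals have a weak stable unit ball. To find the neighborhood they need, they first pull the given points along segments towards a center. This creates a margin, and the size of the neighborhood is then a minimum over finitely many atoms. In our construction, before evaluating $q$, we pull $x$ towards the center $y$, replacing it by $(1-t)y+tx$. The new feature is that $t$ is an analytic function of $x$, defined recursively. Near a given point, all but finitely many terms are pulled into one small ball on which $q$ is holomorphic, and so only finitely many radii of convergence matter.

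In Section 2 we use this to characterize the Banach spaces which admit analytic approximation. For separable spaces the condition is just the existence of a separating analytic function, which answers the question on $c_0$. In Section 3 we remove separability from Kurzweil's theorem. In Section 4 we determine the $L_1$ preduals which admit analytic approximation.

Our notation is standard. Banach spaces are real unless otherwise stated, and polynomials are continuous. $B_X$ is the closed unit ball of $X$, and $B(x,r)$ is the open ball with center $x$ and radius $r$. We write $\wt X$ for the complexification of $X$, with a norm extending that of $X$; for $\ell_1(I)$ we take $\ell_1(I,\C)$. A map $g:U\to Y$ is analytic if, and only if, each point of $U$ is the center of an open ball $W\subset\wt X$ on which there is a holomorphic map $\wt g:W\to\wt Y$ agreeing with $g$ on $W\cap X$. We then say that $g$ \emph{extends to} $W$. The stability of analyticity under composition, the identity principle and the analytic implicit function theorem will be used without comment (see \cite[Chapter 1]{HJ}). We also need two classical facts on holomorphic maps. The second one is Dunford's criterion, applied to the norming space of finitely supported functionals.

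\begin{lemma}\label{hol} (See \cite[Chapter 1]{HJ}, \cite{Mu}.) Let $W$ be an open subset of a complex Banach space.
\begin{enumerate}
\item[i)] A uniform limit of holomorphic maps from $W$ into a complex Banach space is holomorphic.
\item[ii)] A bounded map from $W$ into $\ell_1(I,\C)$ with holomorphic coordinates is holomorphic.
\end{enumerate}
\end{lemma}

\section{Banach spaces admitting analytic approximation}

Besides a separating function, we need a substitute for a dense sequence. The following one is a polynomial version of the conditions used by Toru\'nczyk \cite{To} and Haydon \cite{Hay} to build smooth partitions of unity.

\begin{definition}
A Banach space $X$ has \emph{property} (P) if there are a set $\Gamma$, points $y_\gamma\in X$ ($\gamma\in\Gamma$) and polynomials $P_n:X\to\ell_2(\Gamma)$ ($n\in\N$) such that
$$x\in\overline{\Big\{y_\gamma:\gamma\in\bigcup_{n}\supp P_n(x)\Big\}}\qquad\forall x\in X.$$
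\end{definition}

Every separable space has property (P): take a dense sequence and a constant polynomial with full support. The next lemma puts our hypotheses in a convenient form.

\begin{lemma}\label{normal} Let $X$ be a Banach space.
\begin{enumerate}
\item[i)] If $X$ has a separating analytic function, then there are an analytic function $q:X\to[0,\infty)$ and $\rho\in(0,1]$ such that $q(0)=0$, $q(x)\ge3$ whenever $\|x\|\ge1$, and $q$ extends to $\{z\in\wt X:\|z\|<\rho\}$ with $|\wt q|\le1/3$.
\item[ii)] If $X$ has property {\rm (P)}, then there are points $y_i\in X$ ($i\in I$) and an analytic map $w=(w_i):X\to\ell_1(I)$ such that $w_i\ge0$, $\sum_iw_i\le1$ and
$x\in\overline{\{y_i:w_i(x)>0\}}$ for every $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $q_0$ be analytic with $x_0\in\{q_0<c\}\subset B(x_0,r)$. Put
$$q(x)=3\Big(\frac{q_0(x_0+rx)-q_0(x_0)}{c-q_0(x_0)}\Big)^2$$
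and take $\rho$ small enough.

ii) Choose $c_n>0$ such that $\|c_n\wt P_n(z)\|\le2^{-n}$ for $\|z\|\le n$. Let $I=\N\times\Gamma$ and $y_{(n,\gamma)}=y_\gamma$. By Lemma \ref{hol}, the map $E=(c_nP_n)_n:X\to\ell_2(I)$ is analytic. Squaring the coordinates is a polynomial from $\ell_2(I)$ into $\ell_1(I)$, so we may take $w_i=E_i^2/(1+\|E\|^2)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main} For a real Banach space $X$ the following are equivalent:
\begin{enumerate}
\item[i)] $X$ admits analytic approximation.
\item[ii)] Every continuous map from $X$ into a Hilbert space is a uniform limit of analytic maps.
\item[iii)] $X$ has a separating analytic function and property {\rm (P)}.
\end{enumerate}
\end{theorem}

\begin{proof}
It is clear that i) implies ii). Assume ii). An analytic function at uniform distance less than $1$ from the norm is separating. To get (P), fix $m\in\N$ and take a locally finite continuous partition of unity $(\varphi_\gamma)_{\gamma\in\Gamma_m}$ on $X$ such that each $\varphi_\gamma$ vanishes outside some ball $B(y_\gamma,1/m)$. The map $h=(\sqrt{\varphi_\gamma})_\gamma$ is continuous from $X$ into the unit sphere of $\ell_2(\Gamma_m)$. Pick an analytic $g:X\to\ell_2(\Gamma_m)$ with $\|g-h\|<1$ everywhere.

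Given $x\in X$, we have $\langle g(x),h(x)\rangle>0$. Hence there is $\gamma$ with $g_\gamma(x)\ne0$ and $\|x-y_\gamma\|<1/m$. The analytic function $t\mapsto g_\gamma(tx)$ is not identically zero on $\R$, so one of its Taylor coefficients at $0$ is nonzero. This means that $\gamma\in\supp P(x)$ for some homogeneous term $P$ of the Taylor series of $g$ at $0$. Collecting these terms for all $m$, with $\Gamma$ the disjoint union of the sets $\Gamma_m$, we obtain (P).

Assume now iii), and take $q$, $\rho$, $(y_i)_{i\in I}$ and $w$ from Lemma \ref{normal}. Let $U\subset X$ be open, and let $f:U\to Y$ and $\ep:U\to(0,\infty)$ be continuous. We may assume $\ep\le1$. Put
$$M(x)=\frac{1+\|f(x)\|}{\ep(x)}\qquad\forall x\in U.$$
For $k\in\N$, call $y\in X$ \emph{$k$-admissible} if $\|y\|\le k$, $B(y,1/k)\subset U$ and
\begin{equation}\label{adm}
\|f(x)-f(y)\|\le\frac{\ep(x)}2,\qquad M(x)\le k\qquad\forall x\in B(y,1/k).
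\end{equation}
In that case $\|f(y)\|\le k$. By continuity, if $x\in U$ and $k$ is large enough, then every point of $B(x,1/k)$ is $k$-admissible.

Fix a sequence $(k_j)$ in $\N$ which takes every value infinitely often and satisfies $k_j\le j$. Let $I_j=\{i\in I:y_i\text{ is }k_j\text{-admissible}\}$, and choose $m_j\in\N$ with
$$6j\,(3/4)^{m_j-1}\le 2^{-j-4}j^{-2}.$$
Starting from $s_0=0$, we define functions on $X$, for $j\in\N$ and $i\in I_j$, by
$$\begin{aligned}
\lambda_j(x)&=\frac1{1+\exp\big(j^2(s_{j-1}(x)-\frac12)\big)},\\
t_{ij}(x)&=\lambda_j(x)\big(1-e^{-jw_i(x)}\big),\\
b_{ij}(x)&=6\,t_{ij}(x)\exp\Big(-q\big(8k_j\,t_{ij}(x)(x-y_i)\big)\Big),\\
a_{ij}(x)&=b_{ij}(x)^{m_j},\\
s_j(x)&=s_{j-1}(x)+\sum_{i\in I_j}a_{ij}(x).
\end{aligned}$$
Here $t_{ij}$ is the coefficient which pulls $x$ towards $y_i$. Observe that
\begin{equation}\label{real}
0\le t_{ij}<1,\qquad 0\le b_{ij}\le6t_{ij}\le6jw_i.
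\end{equation}
Thus $A_j:=(a_{ij})_{i\in I_j}$ maps $X$ into $\ell_1(I_j)$, and $s_j$ is finite. Our approximant will be $g=G/D$, where
\begin{equation}\label{GD}
G(x)=\sum_{j=1}^\infty k_j\sum_{i\in I_j}a_{ij}(x)f(y_i),\qquad D(x)=\sum_{j=1}^\infty k_j\sum_{i\in I_j}a_{ij}(x).
\end{equation}

\medskip
\noindent\emph{Step 1. For every $x\in X$ and $j\in\N$,}
\begin{equation}\label{far}
\sum\big\{a_{ij}(x):i\in I_j,\ \|x-y_i\|\ge1/k_j\big\}\le2^{-j-4}j^{-2}.
\end{equation}
Let $i$ be one of these indices. If $t_{ij}(x)\le1/8$, then $b_{ij}(x)\le3/4$. Otherwise the argument of $q$ has norm at least $1$, and $b_{ij}(x)\le6e^{-3}<3/4$. In both cases \eqref{real} gives $a_{ij}(x)\le6jw_i(x)(3/4)^{m_j-1}$. Summing over $i$ we get \eqref{far}.

\medskip
\noindent\emph{Step 2. For every $x\in U$ there is $l$ with $s_l(x)>1/2$.}

Suppose not. Then $\lambda_j(x)\ge1/2$ for every $j$. Take $k$ such that all the points of $B(x,1/k)$ are $k$-admissible. Next take $i\in I$ with $w_i(x)>0$ and $\|x-y_i\|<\rho/(8k)$. Finally take $j$ with $k_j=k$ and $jw_i(x)\ge1$. Then $i\in I_j$ and $t_{ij}(x)\ge\frac12(1-e^{-1})>\frac14$. The argument of $q$ in $b_{ij}(x)$ has norm less than $\rho$, so $b_{ij}(x)\ge\frac32e^{-1/3}>1$. Hence $s_j(x)>1$, a contradiction.

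\medskip
\noindent\emph{Step 3. Each $A_j:X\to\ell_1(I_j)$ is analytic.}

We start with two estimates, which will also be used in Step 4. Fix $x_0\in X$ and put
$$R=\|x_0\|+1,\qquad \eta_j=\frac{\rho}{9j(R+j)}.$$
All the balls in this step and the next one are open balls of $\wt X$ centered at $x_0$. Choose such a ball $W$, of radius at most $1$, to which $w$ extends with $\|\wt w\|_1\le2$. On $W$ we have
\begin{equation}\label{exp}
|1-e^{-j\wt w_i}|\le je^{2j}|\wt w_i|\qquad\forall i\in I,\ j\in\N.
\end{equation}
Moreover, for every ball $V\subset W$ and every $i\in I_j$,
\begin{equation}\label{margin}
\begin{gathered}
\text{if $t_{ij}$ extends to $V$ with $|\wt t_{ij}|\le\eta_j$,}\\
\text{then $a_{ij}$ extends to $V$ with $|\wt a_{ij}|\le9|\wt t_{ij}|$.}
\end{gathered}
\end{equation}
Indeed, for $z\in V$ we have $\|8k_j\wt t_{ij}(z)(z-y_i)\|\le8j\eta_j(R+j)<\rho$. So only the extension of $q$ near the origin is involved, and $b_{ij}$ extends to $V$ with $|\wt b_{ij}|\le6e^{1/3}|\wt t_{ij}|\le9|\wt t_{ij}|\le1$. Then $|\wt b_{ij}^{\,m_j}|\le|\wt b_{ij}|$, which gives \eqref{margin}.

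We now argue by induction on $j$. If $A_1,\dots,A_{j-1}$ are analytic, then so are $s_{j-1}$, $\lambda_j$ and each single function $a_{ij}$. Put $\delta=\eta_j/(4je^{2j})$. Take a ball $V\subset W$ to which $\lambda_j$ extends, and on which $|\wt\lambda_j|\le2$ and $\|\wt w-w(x_0)\|_1<\delta$. The set $J=\{i\in I_j:w_i(x_0)\ge\delta\}$ is finite. For $i\in I_j\setminus J$, \eqref{exp} gives
$$|\wt t_{ij}|\le2je^{2j}|\wt w_i|\le\eta_j\quad\text{on }V.$$
By \eqref{margin}, all these $a_{ij}$ extend to $V$, and $\sum_{i\in I_j\setminus J}|\wt a_{ij}|\le36je^{2j}$. By Lemma \ref{hol}, the map $(a_{ij})_{i\in I_j\setminus J}$ extends to $V$. The finitely many remaining coordinates extend to a common smaller ball. As $x_0$ was arbitrary, $A_j$ is analytic.

\medskip
\noindent\emph{Step 4. The series in \eqref{GD} converge on $U$, and their sums are analytic.}

Let $x_0\in U$, and keep the notation of Step 3. By Step 2 there are $l$ and $d>0$ with $s_l(x_0)>\frac12+2d$. Put
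$$\beta_j=\frac{2je^{2j}}{e^{dj^2}-1},$$
and choose $N\ge l$ such that $\beta_j\le\eta_j$ for every $j>N$ and $\sum_{j>N}9j^2\beta_j\le d$. We have $s_N(x_0)\ge s_l(x_0)$. So, by Step 3, there is a ball $V\subset W$ to which $A_1,\dots,A_N$ extend, and on which $\re\wt s_N>\frac12+2d$.

We claim that every $A_j$ with $j>N$ extends to this same ball $V$, with $\|\wt A_j\|_1\le9\beta_j$. Assume that this holds for the indices strictly between $N$ and $j$. Then $s_{j-1}$ extends to $V$, and $\re\wt s_{j-1}>\frac12+d$ there. Therefore
$$\big|\exp\big(j^2(\wt s_{j-1}-\tfrac12)\big)\big|\ge e^{dj^2}>1,$$
so $\lambda_j$ extends to $V$ with $|\wt\lambda_j|\le1/(e^{dj^2}-1)$. From \eqref{exp} we get $\sum_{i\in I_j}|\wt t_{ij}|\le\beta_j\le\eta_j$ on $V$. Now \eqref{margin} and Lemma \ref{hol} prove the claim for $j$.

The $j$-th term of each series in \eqref{GD} is the composition of $A_j$ with a linear operator whose complexification has norm at most $j^2$. Since $\sum_jj^2\beta_j<\infty$, the extended series converge uniformly on $V$. Hence $G$ and $D$ extend to $V$.

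\medskip
\noindent\emph{Step 5. The error estimate.}

Fix $x\in U$. Call a pair $(i,j)$ with $i\in I_j$ \emph{near} if $\|x-y_i\|<1/k_j$. By Step 2, the sum of all the numbers $a_{ij}(x)$ exceeds $1/2$. By \eqref{far}, the pairs which are not near contribute at most $1/16$ to it. For a near pair, \eqref{adm} gives $k_j\ge M(x)$. Consequently
$$D(x)\ge\tfrac7{16}M(x)>0,$$
and $g=G/D$ is analytic on $U$. Using \eqref{adm} for the near pairs and \eqref{far} for the other ones, we obtain
$$\begin{aligned}
\|G(x)-D(x)f(x)\|&\le\frac{\ep(x)}2D(x)+\sum_{j=1}^\infty j\,\big(j+\|f(x)\|\big)\,2^{-j-4}j^{-2}\\
&\le\frac{\ep(x)}2D(x)+\frac{\ep(x)M(x)}{16}\le\Big(\frac12+\frac17\Big)\ep(x)D(x).
\end{aligned}$$
So $\|g(x)-f(x)\|<\ep(x)$, and i) holds.
\end{proof}

The form of $g$, a quotient of two series whose terms are damped by the preceding ones, goes back to Kurzweil \cite{K1}. The difference is that $t_{ij}$ also appears inside $q$. Because of this, the proof needs no information on the radii of convergence of $q$.

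\begin{corollary}\label{sep} For a separable Banach space $X$ the following are equivalent:
\begin{enumerate}
\item[i)] $X$ admits analytic approximation.
\item[ii)] The norm of $X$ is at finite uniform distance from an analytic function.
\item[iii)] $X$ has a separating analytic function.
\end{enumerate}
These conditions hold if $X$ has an equivalent norm which is analytic away from the origin.
\end{corollary}

\begin{proof}
The implications i) $\Rightarrow$ ii) $\Rightarrow$ iii) are immediate, and iii) $\Rightarrow$ i) follows from Theorem \ref{main}. For the last assertion, write $X=H\oplus\R e$ with $H$ a closed hyperplane. If $|\cdot|$ is the analytic norm, then $q(h+te)=|h+e|+t^2$ is analytic and separating.
\end{proof}

\begin{corollary}\label{c0} The space $c_0$ admits analytic approximation.
\end{corollary}

\begin{proof}
The series $q(x)=\sum_nx_n^{2n}$ converges locally uniformly on the complex space $c_0$, so $q$ is analytic. Also $0\in\{q<1\}\subset B_{c_0}$.
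\end{proof}

\section{Analytic approximation in nonseparable spaces}

By Theorem \ref{main}, in order to remove separability from Kurzweil's theorem it remains to check property (P). We do so for all superreflexive spaces. The operator in the next lemma is essentially the one used by John, Toru\'nczyk and Zizler \cite{JTZ}. We include its construction because we need to recover each vector from the support of its image.

\begin{lemma}\label{super} Let $X$ be a superreflexive Banach space. Then there are $p\in[2,\infty)$, a set $\Delta$, an operator $T:X\to\ell_p(\Delta)$ with $\|T\|\le1$ and separable subspaces $X_\delta\subset X$ ($\delta\in\Delta$) such that
\begin{equation}\label{span}
x\in\overline{\rm span}\,\bigcup\{X_\delta:\delta\in\supp Tx\}\qquad\forall x\in X.
\end{equation}
Moreover, $X$ has property {\rm (P)}.
\end{lemma}

\begin{proof}
By Pisier's theorem \cite{Pi}, we may renorm $X$ so that, for some $p\ge2$ and $c>0$,
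$$\Big\|\frac{u+v}2\Big\|^p+c\|u-v\|^p\le\frac{\|u\|^p+\|v\|^p}2\qquad\forall u,v\in X.$$
If $Q$ is a contractive projection on a subspace of $X$, then $\|Qu\|\le\|(u+Qu)/2\|$, and therefore
\begin{equation}\label{proj}
2c\|u-Qu\|^p\le\|u\|^p-\|Qu\|^p.
\end{equation}

We prove the first assertion, with this $p$, for all closed subspaces $E$ of $X$, by induction on their density. If $E$ is separable, take a sequence $(\varphi_n)$ in $B_{E^*}$ which separates points. Put $\Delta=\N$ and $Tx=(2^{-n}\varphi_n(x))_n$, and let all the subspaces be equal to $E$.

Let now $E$ have uncountable density $\kappa$. Being reflexive, $E$ has a projectional resolution of the identity \cite{Li}, \cite[Chapter VI]{DGZ}. That is, there are contractive projections $(Q_\alpha)_{\alpha\le\kappa}$ on $E$ with $Q_0=0$, $Q_\kappa={\rm Id}$ and $Q_\alpha Q_\beta=Q_{\min(\alpha,\beta)}$, such that $Q_\alpha E$ has density less than $\kappa$ for $\alpha<\kappa$, and $\alpha\mapsto Q_\alpha x$ is norm continuous for each $x$. Put $R_\alpha=Q_{\alpha+1}-Q_\alpha$. By transfinite induction, each $Q_\beta x$ lies in the closed span of $\{R_\alpha x:\alpha<\beta\}$. In particular, $x$ lies in the closed span of all the vectors $R_\alpha x$. By \eqref{proj},
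$$2c\sum_{\alpha<\kappa}\|R_\alpha x\|^p\le\sum_{\alpha<\kappa}\big(\|Q_{\alpha+1}x\|^p-\|Q_\alpha x\|^p\big)\le\|x\|^p.$$
The inductive hypothesis gives contractions $T_\alpha:R_\alpha E\to\ell_p(\Delta_\alpha)$, together with their separable subspaces. Let $\Delta$ be the disjoint union of the sets $\Delta_\alpha$ and put $Tx=(2c)^{1/p}(T_\alpha R_\alpha x)_{\alpha<\kappa}$. Then $\|T\|\le1$ and \eqref{span} holds on $E$. This finishes the induction, and a rescaling of $T$ takes us back to the original norm.

To get (P), let $\Gamma$ be the set of pairs $(\sigma,m)$, where $m\in\N$ and $\sigma=(\delta_1,\dots,\delta_n)$ is a finite, possibly empty, sequence in $\Delta$. For each $\sigma$ let $(y_{\sigma,m})_m$ be dense in $X_{\delta_1}+\dots+X_{\delta_n}$, which is $\{0\}$ when $n=0$. Fix an integer $r\ge p$. For $n\ge0$ define
$$P_n(x)(\sigma,m)=2^{-m}\prod_{l=1}^n\big((Tx)(\delta_l)\big)^r$$
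if $\sigma=(\delta_1,\dots,\delta_n)$ has length $n$, and $P_n(x)(\sigma,m)=0$ otherwise. By H\"older's inequality, $P_n$ is a polynomial from $X$ into $\ell_1(\Gamma)$, and hence into $\ell_2(\Gamma)$. The union of the supports of the vectors $P_n(x)$ contains every pair $(\sigma,m)$ with $\sigma$ a sequence in $\supp Tx$. So (P) follows from \eqref{span}.
\end{proof}

For $X=\ell_2(\Delta)$ only the last paragraph is needed, with $T$ the identity and $X_\delta$ the coordinate axes.

\begin{theorem}\label{nonsep} Every Banach space with a separating polynomial admits analytic approximation. In particular, so do every Hilbert space and every space $L_{2n}(\mu)$, $n\in\N$, whatever their density.
\end{theorem}

\begin{proof}
Write the separating polynomial as $H_1+\dots+H_d$, with $H_k$ homogeneous of degree $k$, and put $q=H_1^2+\dots+H_d^2$. Then $q(0)=0$ and $q$ is bounded away from zero on the unit sphere. Also $q(tx)\ge t^2q(x)$ for $t\ge1$. Hence $q$ is a separating analytic function. Composing it with a smooth real function, we get a bump function with Lipschitz derivative, so the space is superreflexive \cite[Theorem V.3.2]{DGZ}. Now apply Lemma \ref{super} and Theorem \ref{main}. For the examples, use the polynomials $\|x\|^2$ and $\int x^{2n}\,d\mu$.
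\end{proof}

Deville \cite{De} proved that a Banach space which has a $C^\infty$ bump function and contains no copy of $c_0$ has a separating polynomial. On the other hand, a separating analytic function always yields a $C^\infty$ bump function. So we get the following consequence.

\begin{corollary} A Banach space containing no copy of $c_0$ admits analytic approximation if, and only if, it has a $C^\infty$ bump function.
\end{corollary}

We do not know whether a separating analytic function always forces property (P). If it does, then Corollary \ref{sep} holds for all Banach spaces.

\section{Relationship with weak stability}

Let us now return to the spaces studied in \cite{LM}. An $L_1$ predual is a Banach space whose dual is isometric to some $L_1(\mu)$. The ball $B_X$ is \emph{weak stable} if convex combinations of its relatively weakly open subsets are relatively weakly open. By \cite[Theorem 2.3]{LM}, an $L_1$ predual $X$ has a weak stable unit ball if, and only if, $X^*$ is isometric to $\ell_1(\Gamma)$ for some set $\Gamma$.

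We need two lemmas. The first one is a simple case of the construction in \cite{DFH}.

\begin{lemma}\label{boundary} Let $X$ be a Banach space, and assume that there is a sequence $(\varphi_n)$ in $B_{X^*}$ such that $\|x\|=\max_n|\varphi_n(x)|$ for every $x\in X$. Then $X$ has a separating analytic function.
\end{lemma}

\begin{proof}
For $t>\|x\|$ put
$$\Psi(x,t)=\frac1{t^2}+2\sum_{n=1}^\infty\Big(\frac{\varphi_n(x)}t\Big)^{2n}.$$
On a complex neighborhood of each such point, the series is dominated by a convergent geometric series. So $\Psi$ is analytic. We have $\partial\Psi/\partial t<0$, and $\Psi(x,t)\to0$ as $t\to\infty$. Moreover $\Psi(x,t)>1$ when $t$ is close to $\|x\|$. This is clear for $x=0$, and for $x\ne0$ it holds because the maximum is attained. Hence there is a unique $q(x)>\|x\|$ with $\Psi(x,q(x))=1$. The function $q$ is analytic by the implicit function theorem, and its sublevel sets are bounded.
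\end{proof}

Every separable polyhedral space has such a sequence, by a theorem of Fonf \cite{Fo}. Thus all these spaces admit analytic approximation. The second lemma follows ideas of H\'ajek \cite{Ha} on analytic norms in $C(K)$ spaces, together with a classical argument of Pe\l czy\'nski \cite{Pe} on multilinear forms.

\begin{lemma}\label{dpp} If a Banach space $X$ has the Dunford--Pettis property and a separating analytic function, then $X^*$ is separable.
\end{lemma}

\begin{proof}
Take $q$ as in Lemma \ref{normal}, and let $\varphi\in B_{X^*}$. The function $q-\varphi$ is bounded below on $B_X$, vanishes at $0$ and is at least $2$ on the unit sphere. By Ekeland's principle, for every $\eta>0$ there is a point $x$ in the interior of $B_X$ with $\|q'(x)-\varphi\|\le\eta$. Thus
\begin{equation}\label{range}
B_{X^*}\subset\overline{q'(X)}.
\end{equation}
The same argument, applied to a closed separable subspace of $X$, shows that its dual is separable. So $X$ does not contain $\ell_1$, and every bounded sequence in $X$ has a weakly Cauchy subsequence.

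We claim that $L(x^1_k,\dots,x^n_k)\to0$ whenever $L$ is a bounded $n$-linear form, the $n$ sequences are bounded, and one of them is weakly null. This is trivial for $n=1$. Assume it for $n$. By telescoping differences, every bounded $n$-linear form then converges along weakly Cauchy sequences. Let $L$ be $(n+1)$-linear, and suppose that $(x^{n+1}_k)$ is weakly null. It is enough to find a subsequence of any given subsequence along which the limit is zero, so we may assume that the other sequences are weakly Cauchy. Composing with elements of $X^{**}$, we see that $\psi_k=L(x^1_k,\dots,x^n_k,\cdot)$ is weakly Cauchy in $X^*$. The Dunford--Pettis property gives $\psi_k(x^{n+1}_k)\to0$, and the claim is proved.

By the claim and the same telescoping, every homogeneous polynomial from $X$ into $X^*$ maps weakly Cauchy sequences to norm Cauchy sequences. Hence it maps $B_X$ onto a relatively compact set, and its range is separable. Let $Z\subset X^*$ be the closed span of the ranges of the homogeneous terms of the Taylor series of $q'$ at $0$. Then $Z$ is separable. If $x^{**}\in X^{**}$ vanishes on $Z$, the analytic function $x^{**}\circ q'$ vanishes near $0$, and so everywhere. Therefore $q'(X)\subset Z$, and $Z=X^*$ by \eqref{range}.
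\end{proof}

\begin{theorem}\label{predual} For a real $L_1$ predual $X$ the following are equivalent:
\begin{enumerate}
\item[i)] $X$ admits analytic approximation.
\item[ii)] $X$ has a separating analytic function.
\item[iii)] $X^*$ is isometric to $\ell_1(\Gamma)$ for a countable set $\Gamma$.
\item[iv)] $X$ is separable and $B_X$ is weak stable.
\end{enumerate}
In particular, for a compact Hausdorff space $K$, the space $C(K)$ admits analytic approximation if, and only if, $K$ is countable.
\end{theorem}

\begin{proof}
i) $\Rightarrow$ ii) is contained in Theorem \ref{main}.

ii) $\Rightarrow$ iii) The space $X$ has the Dunford--Pettis property, because $X^*=L_1(\mu)$ has it. By Lemma \ref{dpp}, $X^*$ is a separable dual space, so it has the Radon--Nikod\'ym property. An $L_1$ space with this property is isometric to some $\ell_1(\Gamma)$, and $\Gamma$ is countable by separability.

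iii) $\Rightarrow$ i) The space $X$ is separable and $B_{X^*}$ has countably many extreme points. Each $x\in X$ attains its norm at one of them. So Lemma \ref{boundary} and Corollary \ref{sep} apply.

iii) $\Leftrightarrow$ iv) This follows from \cite[Theorem 2.3]{LM}. Indeed, $\ell_1(\Gamma)$ has the Radon--Nikod\'ym property, and the dual of a separable space is separable whenever it has this property \cite[Chapter VII]{DU}.
\end{proof}

For uncountable $\Gamma$, the space $c_0(\Gamma)$ has a weak stable unit ball and admits $C^\infty$ partitions of unity \cite{To}. By Theorem \ref{predual} it does not admit analytic approximation. So separability cannot be dropped in Corollary \ref{c0}, although it can in Kurzweil's theorem.

\end{document}
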